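\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dc}{\mathrm{d}^c}
\newcommand{\e}{\mathrm{e}}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pf}{\noindent {\bf PROOF.} \quad}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\begin{document}

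\begin{center}
\Large{Mahler Measure and the Size of $A$-polynomials}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $P\in\dZ[x,y]$ be irreducible, with Newton polygon $\Delta$, and suppose that the symbol $\{x,y\}$ has finite order $q$ on the curve $P=0$. We prove that $m(P)\geq c\,(\Area(\Delta)/q)^{1/3}$ for an absolute constant $c>0$. The exponent $1/3$ is best possible. The inequality applies, with $q\leq 8$, to the geometric factor of the $A$-polynomial of every one-cusped hyperbolic manifold. Hence only finitely many of these factors have Mahler measure below a given bound, and Boyd's identity between this measure and the volume holds for only finitely many manifolds of bounded volume. The proof combines the arithmetic Hodge index theorem with the lift of the curve to a Heisenberg manifold given by the Chern--Simons invariant.
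\end{abstract}

\section{Introduction}

To a nonzero Laurent polynomial $P\in\dC[x^{\pm},y^{\pm}]$ one attaches its logarithmic Mahler measure
\[
m(P):=\frac{1}{(2\pi\ii)^2}\int_{\TT^2}\log|P(x,y)|\,\frac{\dd x}{x}\frac{\dd y}{y},
\]
where $\TT^2$ is the torus $|x|=|y|=1$. This number is often related to hyperbolic volumes. By Smyth's formula \cite{S}, $\pi m(1+x+y)$ is the volume of the regular ideal tetrahedron. Other ideal polyhedra occur in the formulas of Cassaigne and Maillot \cite{M}, Vandervelde \cite{V} and Lal\'{\i}n \cite{La}.

The most striking examples come from the $A$-polynomial $A_M$ of an orientable one-cusped hyperbolic 3-manifold $M$ of finite volume \cite{CCGLS}. Let $P_M$ be the geometric factor of $A_M$, that is, the irreducible factor over $\dZ$ which comes from deforming the complete structure. Boyd \cite{B1} and Boyd and Rodriguez Villegas \cite{BRV} found many manifolds for which
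\begin{equation}\label{eq:boyd}
\pi m(P_M)=\Vol(M),
\end{equation}
and others for which further terms, the pseudovolumes, appear on the right. Guilloux and March\'e \cite{GM} proved that $\pi m(A_M)\geq\Vol(M)$ when $A_M$ is irreducible over $\dC$, and they remarked that the inequality becomes strict for manifolds of increasing complexity.

This raises the question of how far the Mahler measure really behaves like the volume. By the work of J{\o}rgensen and Thurston \cite{Th}, the volumes of one-cusped manifolds accumulate, because Dehn filling produces infinite families of bounded volume. Mahler measures of integer polynomials accumulate too \cite{B0}, because polynomials of bounded length have bounded measure. An example of this kind is the family $(x^k-1)y-(x^l-1)$, which is compared with $A$-polynomials in \cite{La}. One could expect the two phenomena to correspond to each other. We show that they do not.

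The known lower bounds leave this question open. The bound of \cite{GM} stays bounded under Dehn filling. The bounds of Amoroso and David \cite{AD} and Amoroso and Viada \cite{AV} apply to general irreducible polynomials, and they decrease slowly with the degree. A bound which increases with the size of the polynomial must use a special property of $A$-polynomials. The property that we use is the vanishing of a {\em bounded} multiple of the symbol $\{x,y\}$ in $K_2$. In the evaluation of Mahler measures this symbol is usually considered in $K_2\otimes\dQ$, where its order is lost.

\begin{thm}\label{thm:intro}
There is an absolute constant $c>0$ with the following property. Let $P\in\dZ[x^{\pm},y^{\pm}]$ be irreducible, with Newton polygon $\Delta$, and let $q\geq1$ be an integer. Suppose that $q\{x,y\}=0$ in $K_2$ of the function field of each complex component of the curve $P=0$. Then
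\begin{equation}\label{eq:intro}
m(P)\geq c\left(\frac{\Area(\Delta)}{q}\right)^{1/3}.
\end{equation}
The exponent $1/3$ cannot be increased, even for $q=1$.
\end{thm}

There is no hypothesis on the genus or on the singularities of the curve. For manifolds we obtain the following.

\begin{thm}\label{thm:A}
Let $M$ run over the orientable one-cusped hyperbolic 3-manifolds of finite volume, and let $\Delta_M$ be the Newton polygon of $P_M$.
\begin{enumerate}
\item We have $m(A_M)\geq m(P_M)\geq \frac{c}{2}\,\Area(\Delta_M)^{1/3}$.
\item For every $B$, only finitely many polynomials $P_M$ satisfy $m(P_M)\leq B$, up to units and changes of peripheral basis. In particular, the numbers $m(P_M)$ form a closed discrete subset of $\dR$.
\item For every $V$, only finitely many $M$ with $\Vol(M)\leq V$ satisfy (\ref{eq:boyd}).
\item Among the manifolds whose geometric component of the character variety is defined over $\dR$, only finitely many satisfy $m(A_M)\leq B$.
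\end{enumerate}
\end{thm}

Thus Boyd's conjecture that Mahler measures form a closed set \cite{B0} holds for geometric factors in a very strong form. Part 1 makes the remark of Guilloux and March\'e precise: identity (\ref{eq:boyd}) fails as soon as $\Area(\Delta_M)$ exceeds a fixed multiple of $\Vol(M)^3$.

Here is the idea of the proof. Put $N\approx\Area(\Delta)^{1/2}$ and $\epsilon=m(P)/N$. Near $\TT^2$ the curve looks like a ribbon of length $N$. The condition on $\{x,y\}$ provides a third coordinate besides $\arg x$ and $\arg y$, which for $A$-polynomials is the Chern--Simons invariant. These coordinates map the ribbon to a compact quotient of the Heisenberg group, of volume about $1/q$. We deduce from the arithmetic Hodge index theorem that the image is equidistributed down to scale $\epsilon$. A ball of radius $\epsilon$ in the Heisenberg group has volume about $\epsilon^4$, and about $N/\epsilon$ of them cover the ribbon. Therefore $N\epsilon^3$ is at least of order $1/q$, which is (\ref{eq:intro}).

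Section 2 contains the arithmetic input, which is valid for all irreducible polynomials. The main inequality is proved in section 3. The examples of section 4 show that it is sharp, and section 5 treats $A$-polynomials.

\section{A preliminary inequality}

In sections 2 and 3, $P\in\dZ[x^{\pm},y^{\pm}]$ is irreducible and $\Area(\Delta)>0$. The notation $A\ll A'$ means $|A|\leq CA'$ for an absolute constant $C$, and constants in $O(\cdot)$ are absolute as well.

Let $X$ be the smooth projective model over $\dQ$ of the curve $P=0$. It is geometrically connected over its field of constants, whose degree we call $\kappa$. Thus $X(\dC)$ is a disjoint union of $\kappa$ compact Riemann surfaces, one for each complex factor of $P$. We remove from $X(\dC)$ the zeros and poles of $x$ and $y$, which we call punctures, and we denote the resulting surface by $Y$.

For a puncture $p$ put $o_p=(\ord_px,\ord_py)\neq0$. For $a=(a_1,a_2)\in\dR^2$ put
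\[
u_a=a_1\log|x|+a_2\log|y|,\qquad n(a)=\frac12\sum_p|a\cdot o_p|.
\]
If $a\in\dZ^2$, then $n(a)$ is the degree of the function $z^a:=x^{a_1}y^{a_2}$ on $X(\dC)$. This degree can be read from the Newton polygon, and so for all $a$
\begin{equation}\label{eq:width}
n(a)=\max_{v,v'\in\Delta}\det(a,v-v').
\end{equation}
In particular $n$ is a norm. The components are conjugate, so $z^a$ has degree $n(a)/\kappa$ on each of them.

We write $\dc=*\dd$, so that $\dc\log|f|=\dd\arg f$ for holomorphic $f$. For a real 1-form $\alpha$ we put $|\alpha|^2=\alpha\wedge*\alpha$ and $\|\alpha\|^2=\int_Y|\alpha|^2$. For a vector of forms these quantities are summed over the coordinates. If $a\in\dQ^2$ is nonzero, then
\[
\mu_a:=\frac{\dd\dc|u_a|}{4\pi n(a)}
\]
is a probability measure on $Y$ which depends only on the line spanned by $a$. For $a\in\dZ^2$, the measure $n(a)\mu_a$ is the pullback by $z^a$ of the Haar probability measure on the unit circle. Each component of $Y$ has mass $1/\kappa$.

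\begin{prop}\label{prop:hodge}
Let $a,b\in\dQ^2$ be nonzero and let $f\in C_c^\infty(Y)$ be real. Then
\begin{align}
\int|u_b|\,\dd\mu_a&\leq\frac{2\,|\det(a,b)|\,m(P)}{n(a)},\label{eq:jensen}\\
\left(\int f\,\dd\mu_a-\int f\,\dd\mu_b\right)^2&\leq\frac{|\det(a,b)|\,m(P)}{\pi\,n(a)\,n(b)}\,\|\dd f\|^2.\label{eq:hodge}
\end{align}
\end{prop}

The second inequality is a standard use of the Hodge index theorem. Compare Zhang \cite{Zh}, Chambert-Loir \cite[\S3.4]{CL} and, for the projective line, Fili \cite{Fi}.

\medskip
\pf We may assume that $a,b\in\dZ^2$ and that $d=|\det(a,b)|\neq0$. Then $(z^a,z^b)$ is an isogeny of degree $d$ of $(\dC^*)^2$. The product of the translates of $P$ by its kernel equals $Q(z^a,z^b)$ for a Laurent polynomial $Q$ with coprime integer coefficients. We have $m(Q)=d\,m(P)$, and the divisor of $Q$ is the direct image of the curve $P=0$.

Let $Q_-$ and $Q_+$ be the extreme coefficients of $Q$ with respect to the second variable. They are nonzero integer Laurent polynomials in one variable, so their measures are nonnegative. Jensen's formula gives
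\[
n(a)\int|u_b|\,\dd\mu_a=2m(Q)-m(Q_-)-m(Q_+)\leq2m(Q),
\]
which is (\ref{eq:jensen}).

Let $\overline L_a$ be the pullback by $z^a:X\to\dP^1$ of $\mathcal O(1)$ with its canonical adelic metric, the one which defines the Weil height. Its curvature is $n(a)\mu_a$. We normalize arithmetic intersection numbers over $\dQ$, so that all of $X(\dC)$ contributes. We have $\overline L_a^2=\overline L_b^2=0$. By the projection formula, $\overline L_a\cdot\overline L_b$ is the canonical height of the divisor of $Q$ in $\dP^1\times\dP^1$, which is $m(Q)$ (see \cite{M}).

Complex conjugation preserves $\mu_a$ and $\mu_b$, and averaging $f$ under it does not increase $\|\dd f\|$. So we may assume that $f$ is invariant. Let $\overline{\mathcal O}(f)$ be the trivial bundle with $\|1\|=\e^{-f}$ on $X(\dC)$ and the trivial metric at the finite places.

The Hodge index theorem of Faltings \cite{Fa} and Hriljac \cite{Hr}, in the form \cite[Theorem 1.3]{YZ}, states the following. On a smooth projective geometrically connected curve over a number field, an integrable adelic line bundle of degree zero has self-intersection at most zero. We apply it to an integer multiple of $\overline L_a/n(a)-\overline L_b/n(b)+\overline{\mathcal O}(tf)$ and get
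\[
-\frac{2m(Q)}{n(a)n(b)}+2t\int f\,\dd(\mu_a-\mu_b)-\frac{t^2}{2\pi}\|\dd f\|^2\leq0
\]
for all real $t$. Inequality (\ref{eq:hodge}) expresses that the discriminant is nonpositive.
\qed

We now choose coordinates in which the norm $n$ is nearly round. By John's ellipse theorem and the density of $SL_2(\dQ)$ in $SL_2(\dR)$, there are a basis $e_1,e_2$ of $\dQ^2$ with determinant 1 and a number $N>0$ such that
\begin{equation}\label{eq:john}
N|a|\leq n(a)\leq2N|a|,
\end{equation}
where $|a|$ is the Euclidean norm in this basis. From now on $a$ is written in this basis and $o_p$ in the dual one. Determinants and areas do not change. By (\ref{eq:width}), $n$ is the support function of a rotated copy of $\Delta-\Delta$, and therefore
\begin{equation}\label{eq:areaN}
\Area(\Delta)\leq4\pi N^2.
\end{equation}

Fix a positive number $B\geq m(P)$ and put
\[
\epsilon=\frac BN,\qquad \mu=\mu_{e_1},\qquad u=(u_1,u_2)=(u_{e_1},u_{e_2}),\qquad \dd\theta_i=\dc u_i,
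\]
\[
R=\sqrt{|u|^2+\epsilon^2},\qquad \chi=(\chi_1,\chi_2)=\frac uR .
\]
The function $R$ is smooth and proper on $Y$, and the forms $\dd\theta_i$ are closed. Since $u_1=0$ on the support of $\mu$, inequality (\ref{eq:jensen}) gives
\begin{equation}\label{eq:tail}
\mu\{|u|\geq t\}\leq\frac{2\epsilon}{t}\qquad(t>0).
\end{equation}
The interpretation of $n$ as a degree gives $\int_Yg(u_i)|\dd u_i|^2=2\pi n(e_i)\int_\dR g$ for every Borel function $g\geq0$. Consequently
\begin{equation}\label{eq:area}
\int_{|u|\leq t}|\dd u|^2\ll Nt,\qquad\int_Y\frac{\epsilon^2}{R^2}|\dd u|^2\ll N\epsilon=B.
\end{equation}
We also fix a smooth function $\beta:[0,\infty)\to[0,1]$ which is 1 on $[0,2]$ and 0 on $[3,\infty)$.

The next lemma says that the Mahler measure controls the variation of the direction of $u$.

\begin{lem}\label{lem:energy}
We have $\int_YR^2|\dd\chi|^2\ll B$.
\end{lem}

\pf The $u_i$ are harmonic, so $\dd\dc(R^2/2)=|\dd u|^2$. The vector $(u,\epsilon)/R$ has length one and its first two coordinates are $\chi$. Hence
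\begin{equation}\label{eq:ddcR}
R\,\dd\dc R=|\dd u|^2-|\dd R|^2\geq R^2|\dd\chi|^2 .
\end{equation}
For $T>0$, Stokes' theorem and (\ref{eq:area}) give
\[
\int\beta(R/T)\,\dd\dc R=-\frac1T\int\beta'(R/T)\,|\dd R|^2\ll N.
\]
Thus the nonnegative form $\dd\dc R$ has total mass $\ll N$.

Put $\Lambda(t)=t\beta(t/T)$ and $f=\Lambda(R)\in C_c^\infty(Y)$. We have $\Lambda'\ll1$ and $\Lambda''\ll1/T$, and $\Lambda$ vanishes beyond $3T$. So the form $\dd\dc f=\Lambda'(R)\,\dd\dc R+\Lambda''(R)|\dd R|^2$ has total variation $\ll N$. As $0\leq R-|u|\leq\epsilon$,
\begin{equation}\label{eq:fR}
\int f\,\dd\dc R=\int R\,\dd\dc f=\int|u|\,\dd\dc f+O(B).
\end{equation}
Let $a$ be a rational unit vector. Since $0\leq f\leq|u_1|+|u_2|+\epsilon$, inequality (\ref{eq:jensen}) gives
\[
\int|u_a|\,\dd\dc f=4\pi n(a)\int f\,\dd\mu_a\ll B.
\]
By continuity the left side is $\ll B$ for every unit vector $a$. Now $|u|=\frac14\int_{|a|=1}|u_a|\,\dd a$, where $\dd a$ is arc length, so (\ref{eq:fR}) is $\ll B$. Let $T\to\infty$ and use (\ref{eq:ddcR}).
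\qed

\begin{lem}\label{lem:tensor}
There is a symmetric matrix $(t_{ij})$, with both eigenvalues at least $\pi N$, such that for $i,j\in\{1,2\}$ and every real $f\in C_c^\infty(Y)$,
\[
\int_Yf\,\dd\chi_j\wedge\dd\theta_i=t_{ij}\int f\,\dd\mu+O\big(B^{1/2}\|\dd f\|\big).
\]
\end{lem}

\pf Put $\psi=u_i\chi_j$ and $h=u_iu_j/|u|$, with $h=0$ where $u=0$. We have
\[
\dd\chi_j\wedge\dd\theta_i=\dd\dc\psi-\dd(u_i\,\dc\chi_j),
\]
and $\|u_i\,\dc\chi_j\|^2\ll B$ by Lemma \ref{lem:energy}. As a function of $u$, the difference $\psi-h=h\,(|u|/R-1)$ is Lipschitz, with gradient $\ll\epsilon^2/R^2\leq\epsilon/R$. So $\|\dd(\psi-h)\|^2\ll B$ by (\ref{eq:area}). Integration by parts and the Cauchy--Schwarz inequality now give
\begin{equation}\label{eq:toh}
\int f\,\dd\chi_j\wedge\dd\theta_i=\int h\,\dd\dc f+O\big(B^{1/2}\|\dd f\|\big).
\end{equation}

The integrals over $[0,2\pi]$ of $|\cos|$, $|\cos|^3$ and $|\cos|\sin^2$ are $4$, $8/3$ and $4/3$. It follows that for $w\in\dR^2\setminus\{0\}$,
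\begin{equation}\label{eq:cosine}
\frac{w_iw_j}{|w|}=\int_{|a|=1}|a\cdot w|\,\sigma_{ij}(a)\,\dd a,\qquad \sigma_{ij}(a)=\frac{3a_ia_j-\delta_{ij}}{4}.
\end{equation}
By (\ref{eq:hodge}) with $b=e_1$ and (\ref{eq:john}),
\[
\int|u_a|\,\dd\dc f=4\pi n(a)\int f\,\dd\mu+O\big(B^{1/2}\|\dd f\|\big)
\]
for rational unit vectors $a$, and by continuity for all unit vectors. We integrate this against $\sigma_{ij}$ and insert the result in (\ref{eq:toh}). This proves the formula, with
\[
t_{ij}=4\pi\int_{|a|=1}n(a)\,\sigma_{ij}(a)\,\dd a=2\pi\sum_p\frac{o_{p,i}\,o_{p,j}}{|o_p|},
\]
where we used (\ref{eq:cosine}) again. Finally $\sum_p|o_p|\leq2n(e_1)+2n(e_2)\leq8N$. For a unit vector $b$, the Cauchy--Schwarz inequality gives
\[
\sum_{i,j}t_{ij}b_ib_j=2\pi\sum_p\frac{(b\cdot o_p)^2}{|o_p|}\geq2\pi\,\frac{(2n(b))^2}{8N}\geq\pi N.
\]
\qed

\section{The main result}

It is convenient to give a name to our hypothesis. We write $K_2$ additively.

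\begin{defi}
Let $q$ be a positive integer. We say that $P$ has level $q$ if $q\{x,y\}=0$ in $K_2$ of the field of meromorphic functions of each component of $X(\dC)$.
\end{defi}

The components are conjugate under automorphisms of $\dC$, so it is enough to check one of them. In this section $P$ has level $q$.

The Heisenberg group is $\cH=\dR^2\times\dR$ with the law
\[
(\theta,s)(\theta',s')=\left(\theta+\theta',\ s+s'+\tfrac12\det(\theta,\theta')\right).
\]
Lebesgue measure, denoted $\vol$, is invariant on both sides. The vector fields
\[
W_1=\partial_{\theta_1}-\frac{\theta_2}{2}\partial_s,\qquad W_2=\partial_{\theta_2}+\frac{\theta_1}{2}\partial_s,\qquad Z=[W_1,W_2]=\partial_s
\]
are left invariant. The dual frame is $\dd\theta_1$, $\dd\theta_2$ and $\omega=\dd s-\frac12(\theta_1\dd\theta_2-\theta_2\dd\theta_1)$.

The next lemma is a real form of the description of the regulator by the Heisenberg group (see Bloch \cite{Bl}). For $A$-polynomials the third coordinate is the Chern--Simons invariant of Kirk and Klassen \cite{KK}, and the condition on the periods is known as the Bohr--Sommerfeld condition \cite{LW}, \cite{GS}.

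\begin{lem}\label{lem:lift}
There is a cocompact lattice $\Gamma\subset\cH$, of covolume $8\pi^4/q$, with the following property. Let $\cN$ be the disjoint union of $\kappa$ copies of $\Gamma\backslash\cH$. There is a smooth map $\Phi:Y\to\cN$, sending distinct components to distinct copies, such that
\[
\Phi^*\dd\theta_i=\dc u_i,\qquad\Phi^*\omega=-\tfrac12(u_1\dd u_2-u_2\dd u_1).
\]
\end{lem}

\pf The group $SL_2(\dR)$ acts on $\cH$ through the variable $\theta$, by automorphisms which preserve $\omega$ and $\vol$. So we may work in the original coordinates, where $u=(\log|x|,\log|y|)$. We take $\Gamma=(2\pi\dZ)^2\times\frac{2\pi^2}{q}\dZ$.

Fix a component of $Y$. On its universal cover choose branches $\xi_1=\log x$ and $\xi_2=\log y$, and write $\xi_j=u_j+\ii\theta_j$. For a loop $\gamma$ based at $p_0$ put
\[
I(\gamma)=\int_\gamma\xi_1\,\dd\xi_2-\xi_2(p_0)\int_\gamma\dd\xi_1 .
\]
The regulator of Beilinson \cite{Be} and Bloch \cite{Bl} is a homomorphism from $K_2$ of the function field to the direct limit of the groups $H^1(U,\dC^*)$ over Zariski open sets $U$. It sends $\{x,y\}$ to the character $\gamma\mapsto\exp(I(\gamma)/2\pi\ii)$. Every loop can be deformed into $U$. Hence $I(\gamma)\in\frac{4\pi^2}{q}\dZ$ for all $\gamma$.

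Let $S$ be a primitive of $\frac12(\xi_1\dd\xi_2-\xi_2\dd\xi_1)$ and put $s=-\re S$. If the deck transformation $\gamma$ adds $2\pi\ii(k,l)$ to $(\xi_1,\xi_2)$, then
\[
S\circ\gamma=S+\pi\ii(k\xi_2-l\xi_1)+c_\gamma
\]
for a constant $c_\gamma$. Evaluating at $p_0$ we find $c_\gamma=I(\gamma)+2\pi^2kl\in\frac{2\pi^2}{q}\dZ$. Therefore
\[
(\theta,s)\circ\gamma=(2\pi k,2\pi l,-c_\gamma)\cdot(\theta,s),
\]
and $(\theta,s)$ descends to a map to $\Gamma\backslash\cH$. The formula for $\Phi^*\omega$ is obtained by taking the real part of $\dd S$.
\qed

We first show that the measure $\Phi_*\mu$ is almost invariant under $W_1$ and $W_2$.

\begin{lem}\label{lem:inv}
Let $\rho\geq\epsilon$. Let $F$ be a smooth real function on $\cN$ such that $|W_{i_1}\cdots W_{i_r}F|\leq\rho^{1-r}$ for $0\leq r\leq3$ and all choices of indices. Then
\[
\int(W_iF)\circ\Phi\ \dd\mu\ll(\epsilon/\rho)^{1/2}\qquad(i=1,2).
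\]
\end{lem}

\pf We omit $\Phi$ from the notation. Put $\beta_\rho=\beta(R/\rho)$ and $f_i=\beta_\rho\,W_iF$. These functions are supported in the compact set $\{R\leq3\rho\}$. By Stokes' theorem, for $j=1,2$,
\begin{align*}
0&=\int_Y\dd\chi_j\wedge\dd(\beta_\rho F)\\
&=\sum_i\int f_i\,\dd\chi_j\wedge\dd\theta_i+\int\beta_\rho\,(ZF)\,\dd\chi_j\wedge\omega+\int F\,\dd\chi_j\wedge\dd\beta_\rho .
\end{align*}
We have $|ZF|\leq2/\rho$ and $|\omega|\leq R|\dd u|$. We also have $|F\,\dd\beta_\rho|\ll|\dd u|$, and $R\geq2\rho$ on the support of $\dd\beta_\rho$. So by Lemma \ref{lem:energy} and (\ref{eq:area}), the last two integrals are
\[
\ll\frac1\rho\int_{R\leq3\rho}R\,|\dd\chi|\,|\dd u|\ll\frac{B^{1/2}(N\rho)^{1/2}}{\rho}=\left(\frac{BN}{\rho}\right)^{1/2}.
\]
Next, $|W_jW_iF|\leq1/\rho$ and $|ZW_iF|\leq2/\rho^2$, while $|\omega|\ll\rho|\dd u|$ on the support of $\beta_\rho$. Thus $|\dd f_i|\ll|\dd u|/\rho$, and $\|\dd f_i\|^2\ll N/\rho$ by (\ref{eq:area}). Lemma \ref{lem:tensor} now gives
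\[
\sum_it_{ij}\int f_i\,\dd\mu\ll\left(\frac{BN}{\rho}\right)^{1/2}\qquad(j=1,2).
\]
Inverting the matrix $(t_{ij})$ we get $\int f_i\,\dd\mu\ll(\epsilon/\rho)^{1/2}$. Finally $\beta_\rho=1$ where $|u|\leq\rho$. By (\ref{eq:tail}), removing $\beta_\rho$ changes the integral by at most $2\epsilon/\rho$.
\qed

Let $U_\rho=\{(\theta,s):|\theta|\leq\rho,\ |s|\leq\rho^2\}$. This set is stable under inversion, it has volume $2\pi\rho^4$, and $U_\rho U_{2\rho}\subset U_{3\rho}$. For $\varphi\in C_c^\infty(\cH)$ and a bounded Borel function $G$ on $\cN$ put
\[
\varphi_\rho(\theta,s)=\rho^{-4}\varphi(\theta/\rho,s/\rho^2),\qquad(G*\varphi)(z)=\int_\cH G(zh^{-1})\varphi(h)\,\dd h.
\]
Then $G*\varphi_\rho$ is smooth and
\begin{equation}\label{eq:conv}
W_i(G*\varphi_\rho)=\rho^{-1}\,G*(W_i\varphi)_\rho .
\end{equation}
We fix once and for all a smooth function $\varphi\geq0$, supported in $U_1$, with integral 1.

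\begin{prop}\label{prop:equi}
If $G$ is a real Borel function on $\cN$ with $|G|\leq1$, and $\rho\geq\epsilon$, then
\[
\int(G*\varphi_\rho)\circ\Phi\ \dd\mu=\frac{1}{\vol(\cN)}\int_\cN G+O\big((\epsilon/\rho)^{1/2}\big).
\]
\end{prop}

\pf The function $\varphi-\varphi_2$ has integral zero, so it is the Euclidean divergence of a smooth vector field with compact support. For any function $g$,
\[
\partial_{\theta_1}g=W_1g+Z(\theta_2g/2),\quad\partial_{\theta_2}g=W_2g-Z(\theta_1g/2),\quad Zg=W_1W_2g-W_2W_1g .
\]
Hence $\varphi-\varphi_2=W_1\varphi^{(1)}+W_2\varphi^{(2)}$ with fixed functions $\varphi^{(i)}\in C_c^\infty(\cH)$. By (\ref{eq:conv}),
\[
G*\varphi_\rho-G*\varphi_{2\rho}=W_1F_1+W_2F_2,\qquad F_i=\rho\,G*\varphi^{(i)}_\rho,
\]
and the $F_i$ satisfy the hypotheses of Lemma \ref{lem:inv} up to an absolute constant factor. So
\[
\int\big(G*\varphi_\rho-G*\varphi_{2\rho}\big)\circ\Phi\ \dd\mu\ll(\epsilon/\rho)^{1/2}.
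\]
We apply this to $\rho,2\rho,4\rho,\dots$ and sum the geometric series.

It remains to find the limit of the integral as $\rho\to\infty$. By (\ref{eq:conv}) the derivatives of $G*\varphi_\rho$ along $W_1$, $W_2$ and $Z$ tend to zero uniformly. On each copy of the compact connected manifold $\Gamma\backslash\cH$, this function has the same mean as $G$, and so it converges uniformly to that mean. Each copy has mass $1/\kappa$ for $\Phi_*\mu$, and the result follows.
\qed

On the other hand, the image of the curve is thin. Put $Y_\rho=\{|u|\leq\rho\}\subset Y$.

\begin{lem}\label{lem:thin}
For every $\rho>0$, the compact set $\Omega_\rho=\Phi(Y_\rho)\,U_\rho\subset\cN$ has volume $\ll N\rho^3$.
\end{lem}

\pf We work with one component $Y'$ of $Y$ and its copy of $\Gamma\backslash\cH$. Consider the covering
\[
\widehat Y=\{(p,h)\in Y'\times\cH:\ \Phi(p)=\Gamma h\}
\]
of $Y'$. The map $\zeta=u(p)+\ii\theta(h)$ from $\widehat Y$ to $\dC^2$ is holomorphic and nowhere locally constant. We give $\widehat Y$ the induced metric. It may have isolated cone points, and its area form is $|\dd u|^2$.

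Let $(p_0,h_0)\in\widehat Y$ with $p_0\in Y_\rho$, and let $\delta$ be the intrinsic distance to this point. Along a path of length at most $\rho$ which starts there, write $h=h_0\cdot(\theta',s')$. Then $|u|\leq2\rho$ and $|\theta'|\leq\rho$. By Lemma \ref{lem:lift} and the left invariance of $\omega$,
\[
\dd s'=\tfrac12\det(\theta',\dd\theta')-\tfrac12\det(u,\dd u),
\]
so $|s'|\leq\frac32\rho^2$. Thus
\begin{equation}\label{eq:ball}
\{\delta<\rho\}\subset Y_{2\rho}\times h_0U_{2\rho},
\end{equation}
and in particular this ball is relatively compact.

The ball has area at least $\pi\rho^2$, by the usual monotonicity argument for minimal surfaces, which we recall. For $0<t\leq\rho$ let $\mathcal A(t)$ be the area of $\{\delta<t\}$, and put
\[
J(t)=\int\max(t-\delta,0)\,|\dd u|^2=\int_0^t\mathcal A .
\]
The function $g=|\zeta-\zeta(p_0,h_0)|^2$ satisfies $\dd\dc g=4|\dd u|^2$, and its gradient has length at most $2\delta$. Integrating by parts,
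\[
4J(t)\leq2\int_{\delta<t}\delta\,|\dd u|^2=2\big(t\mathcal A(t)-J(t)\big).
\]
So $t\mathcal A(t)\geq3J(t)$, and $J(t)/t^3$ is nondecreasing. Its limit at $0$ is at least $\pi/3$, because all cone angles are positive multiples of $2\pi$. Hence $\mathcal A(\rho)\geq\pi\rho^2$.

For $z\in\cH$ let $E(z)$ be the area of $\widehat Y\cap(Y_{2\rho}\times zU_{3\rho})$. This is a function on $\Gamma\backslash\cH$. If $z\in h_0U_\rho$ with $(p_0,h_0)$ as above, then $h_0U_{2\rho}\subset zU_{3\rho}$. So (\ref{eq:ball}) shows that $E\geq\pi\rho^2$ on the part of $\Omega_\rho$ which lies in our copy. By unfolding,
\[
\int_{\Gamma\backslash\cH}E=\vol(U_{3\rho})\int_{Y'\cap Y_{2\rho}}|\dd u|^2 .
\]
Summing over the components and using (\ref{eq:area}), we get $\rho^2\,\vol(\Omega_\rho)\ll\rho^4\cdot N\rho$.
\qed

We can now prove inequality (\ref{eq:intro}) in a slightly stronger form.

\begin{thm}\label{thm:main}
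There is an absolute constant $c>0$ with the following property. Let $P\in\dZ[x^{\pm},y^{\pm}]$ be irreducible of level $q$, with $\kappa$ irreducible factors over $\dC$, and suppose that $\Area(\Delta)>0$. Then
\[
m(P)\geq c\left(\frac{\kappa\,\Area(\Delta)}{q}\right)^{1/3}.
\]
\end{thm}

\pf Let $\rho\geq\epsilon$ and let $G$ be the characteristic function of $\Omega_\rho$. Then $G*\varphi_\rho$ is nonnegative, and it equals 1 on $\Phi(Y_\rho)$. By Proposition \ref{prop:equi} and (\ref{eq:tail}),
\[
\frac{\vol(\Omega_\rho)}{\vol(\cN)}\geq1-\frac{2\epsilon}{\rho}-O\big((\epsilon/\rho)^{1/2}\big).
\]
The right side is at least $1/2$ for $\rho=C_0\epsilon$, where $C_0$ is a large absolute constant. With this choice Lemma \ref{lem:thin} gives
\[
\frac{4\pi^4\kappa}{q}=\frac{\vol(\cN)}{2}\leq\vol(\Omega_\rho)\ll N\epsilon^3=\frac{B^3}{N^2}.
\]
By (\ref{eq:areaN}) we obtain $\kappa\,\Area(\Delta)/q\ll B^3$. Since $B$ was any positive number with $B\geq m(P)$, the theorem follows.
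\qed

Each complex component of the curve has normalized height $m(P)/\kappa$ and a Newton polygon of area $\Area(\Delta)/\kappa^2$. So the factor $\kappa$ means that (\ref{eq:intro}) also holds for irreducible curves over $\overline\dQ$, with the normalized height in place of $m(P)$.

\begin{cor}\label{cor:finite}
Given $q$ and $B$, there are only finitely many irreducible $P\in\dZ[x^{\pm},y^{\pm}]$ of level $q$ with $\Area(\Delta)>0$ and $m(P)\leq B$, up to units and monomial changes of variables in $GL_2(\dZ)$.
\end{cor}

\pf We have $\Area(\Delta)\ll qB^3$. Up to $GL_2(\dZ)$ and translations, there are finitely many lattice polygons of bounded positive area \cite{LZ}. Once the polygon is fixed, the coefficients of $P$ are integers bounded by $2^{\deg_xP+\deg_yP}\e^B$, by Mahler's inequality \cite{Ma}.
\qed

\section{Some examples}

The first two examples show the role of the level.

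\begin{ex}\label{ex:lalin}
For coprime positive integers $k,l$ with $k+l>2$, consider the curve
\[
y=\frac{1-x^l}{1-x^k}.
\]
\end{ex}

This is the case $t=1$ of the family studied in \cite{La}. The irreducible equation is $P=\big((x^k-1)y-(x^l-1)\big)/(x-1)$, and $\Area(\Delta)=(k+l-2)/2$. The numerator has $L^2$ norm 2 on $\TT^2$, so $m(P)\leq\log2$. Moreover
\[
kl\{x,y\}=k\{x^l,1-x^l\}-l\{x^k,1-x^k\}=0.
\]
So the vanishing of $\{x,y\}$ in $K_2\otimes\dQ$ does not force the measure to grow with the polygon. In \cite{La} these curves are made to fit a system of gluing equations by passing, essentially, to the $kl$-th power of $y$. This brings the level down to 1, and it multiplies the Mahler measure by $kl$. By Corollary \ref{cor:finite}, no modification can give infinitely many inequivalent curves with both the level and the measure bounded.

\begin{ex}
Let $P=1-x^k-y^l$ with $k,l\geq1$.
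\end{ex}

This polynomial has level $kl$, its polygon has area $kl/2$, and $m(P)=m(1+x+y)$. Both sides of (\ref{eq:intro}) are independent of $k$ and $l$. So $q$ cannot be replaced by a smaller power of $q$.

\medskip
The last example completes the proof of Theorem \ref{thm:intro}.

\begin{ex}\label{ex:sharp}
For $r\geq2$, let
\[
P_r=y-\prod_{k=1}^r(1-x^k)^k .
\]
Then $P_r$ is irreducible of level 1, its polygon has area at least $r^3/6$, and $m(P_r)\ll r\log^2r$.
\end{ex}

Indeed, $\{x,y\}=\sum_k\{x^k,1-x^k\}=0$, and the polygon is a triangle with base $\sum_kk^2$ and height 1. By Jensen's formula, $m(P_r)$ is at most the $L^1$ norm on the circle of
\[
\sum_{k=1}^rk\log|1-\e^{\ii kt}|=-\sum_{j\geq1}\frac1j\sum_{k=1}^rk\cos(jkt).
\]
The sum $\sum_kk\cos(kt)$ is the sum of the $r$ functions $\sum_{k=l}^r\cos(kt)$, $1\leq l\leq r$. Each of them has $L^1$ norm $\ll\log r$, by the estimate for the Dirichlet kernel. So the terms with $j\leq r^2$ contribute $\ll r\log^2r$. For each $k$, the tail $\sum_{j>r^2}\cos(jkt)/j$ has $L^2$ norm $\ll1/r$. So the remaining terms contribute $\ll\sum_kk/r\ll r$.
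\qed

\section{The case of $A$-polynomials}

Let $M$ be as in Theorem \ref{thm:A}, and fix a basis of the fundamental group of the cusp torus. Let $\cX$ be a component of the $SL_2(\dC)$ character variety which contains a lift of the holonomy of the complete structure. It is a curve, called a geometric component. Our statements hold for every choice of $\cX$.

Let $x$ and $y$ be the eigenvalues of the two basis elements on a common eigenvector. Near the complete structure they describe a smooth branch through one of the points $(\pm1,\pm1)$. At this point $\dd\log y/\dd\log x$ is the cusp shape $\tau$, which is not real \cite{NZ}. The Zariski closure of the branch is an irreducible curve $C_M$ defined over $\overline\dQ$, and $P_M$ is the irreducible integer polynomial which vanishes on it. It divides $A_M$. Since $\tau\notin\dQ$, no nontrivial monomial is constant on $C_M$, and so $\Area(\Delta_M)>0$.

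The symbol $\{x,y\}$ is torsion by \cite{CCGLS}. We need a bound for its order which does not depend on $M$. It comes from the same argument, together with a theorem of Dunfield \cite[Theorem 3.1]{Du}: the restriction map from a geometric component of the $PSL_2(\dC)$ character variety to the character variety of the cusp torus is birational onto its image.

\begin{prop}\label{prop:eight}
The polynomial $P_M$ has level 8.
\end{prop}

\pf Let $K=\dC(C_M)$, and let $\overline\cX$ be the image of $\cX$ in the $PSL_2(\dC)$ character variety. The curve $C_M$ dominates the restriction of $\overline\cX$ to the cusp torus. So Dunfield's theorem gives an inclusion $\dC(\overline\cX)\subset K$.

Over a finite Galois extension $K'$ of $K$ there is a representation $\varrho:\pi_1(M)\to PGL_2(K')$ whose character is the generic point of $\overline\cX$. Its image is Zariski dense, because this is true for the holonomy. The character of $\varrho$ is defined over $K$. Hence each Galois conjugate of $\varrho$ is conjugate to $\varrho$ by a unique element of $PGL_2(K')$, and these elements form a cocycle. The Brauer group of $K$ is trivial by Tsen's theorem, so the cocycle is a coboundary. We may therefore assume that $\varrho$ takes values in $PGL_2(K)$.

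Now compose $\varrho$ with the adjoint representation $PGL_2(K)\to SL_3(K)$. The two peripheral generators go to commuting matrices, each with distinct eigenvalues in $K$. In a suitable basis of $K^3$ they are
\[
\mathrm{diag}(x^2,1,x^{-2})\quad\mbox{and}\quad\mathrm{diag}(y^2,1,y^{-2}).
\]
The image of the fundamental class of the torus in $H_2(SL(K),\dZ)=K_2(K)$ is, up to sign, the commutator of lifts of these matrices to the Steinberg group. By \cite[\S8]{Mi} this commutator is $\{x^2,y^2\}+\{x^{-2},y^{-2}\}=8\{x,y\}$. The torus bounds in $M$, so the class is zero.
\qed

\noindent{\bf PROOF OF THEOREM \ref{thm:A}.}\quad The quotient $A_M/P_M$ has integer coefficients, so its measure is nonnegative. Parts 1 and 2 now follow from Proposition \ref{prop:eight}, Theorem \ref{thm:main} and Corollary \ref{cor:finite}.

For the other two parts we use the theorem of J{\o}rgensen and Thurston that only finitely many hyperbolic 3-manifolds have a given volume \cite{Th}. If (\ref{eq:boyd}) holds and $\Vol(M)\leq V$, then $m(P_M)\leq V/\pi$. By part 2, the number $\Vol(M)=\pi m(P_M)$ lies in a finite set. This proves part 3.

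Suppose now that $\cX$ is defined over $\dR$. Then it contains both the character of the complete structure and its complex conjugate, whose volumes are $\Vol(M)$ and $-\Vol(M)$. Consider the curve of pairs formed by a character in $\cX$ and a choice of eigenvalues $(x,y)$. Let $\widetilde\cX$ be the normalization of its component that contains the branch described above. This curve is connected, it maps onto $\cX$, and it maps to the normalization of $C_M$.

By Hodgson's formula (\cite[\S4.5]{CCGLS}, see also \cite{Du}, \cite{GM}), the differential of the volume on $\widetilde\cX$ is a universal constant multiple of
\[
\eta(x,y)=\log|x|\,\dd\arg y-\log|y|\,\dd\arg x .
\]
This form is exact on the normalization of $C_M$, since $\{x,y\}$ is torsion. So, up to that constant, $2\Vol(M)$ is the difference between the values of a primitive of $\eta$ at two of the finitely many points lying over $(\pm1,\pm1)$. Thus $P_M$ determines $\Vol(M)$ up to finitely many possibilities, and part 4 follows from part 2.
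\qed

The Mahler measure also bounds several classical invariants. Recall from \cite{CCGLS} that the slopes of the sides of $\Delta_M$ are boundary slopes of essential surfaces in $M$.

\begin{cor}
The distance between any two of these slopes is $\ll m(P_M)^3$. The degree of the cusp field $\dQ(\tau)$ is $\ll m(P_M)^{3/2}$. The sum of the absolute values of the coefficients of $A_M$ is at least $\exp\big(\frac c2\Area(\Delta_M)^{1/3}\big)$.
\end{cor}

\pf If $v$ and $v'$ are side vectors of a convex polygon, then $|\det(v,v')|$ is at most twice the area. This gives the first claim.

The point $(\pm1,\pm1)$ of the complete structure is rational, and the curve $P_M=0$ has a tangent of slope $\pm\tau$ there. So the multiplicity of this point is at least $[\dQ(\tau):\dQ]$. For every primitive $a\in\dZ^2$, restricting $P_M$ to the coset $z^a=\pm1$ through the point shows that the multiplicity is at most $n(a)$. By (\ref{eq:width}) and Minkowski's theorem, some such $a$ has $n(a)\ll\Area(\Delta_M)^{1/2}$. This gives the second claim.

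The third claim holds because $\e^{m(A_M)}$ is at most the sum of the absolute values of the coefficients of $A_M$.
\qed

Parts 1 and 2 of Theorem \ref{thm:A} do not extend to arbitrary factors of $A$-polynomials. Guilloux and March\'e \cite{GM} proved that every curve on which $\{x,y\}$ is torsion occurs in the $A$-polynomial of some 3-manifold, and this includes the curves of Example \ref{ex:lalin}. Theorem \ref{thm:A} shows that only finitely many of those curves can be geometric factors.

\section{Final Remark}

We have not decided which manifolds of large volume satisfy (\ref{eq:boyd}). We know only that their volumes form a discrete set and that their polygons have area $\ll\Vol(M)^3$. Also, Example \ref{ex:sharp} shows that the exponent $1/3$ is optimal among polynomials of bounded level, but we do not know whether it is optimal among geometric factors. The only use of the level in our proof was to control the real parts of the periods $I(\gamma)$. A better exponent for manifolds would need a property of $P_M$ which goes beyond the vanishing of the symbol.

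\end{document}
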